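\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\s}{\mathbb S}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sstr}{sstr}

\title{Digraphs, Orientations, and Vertex Connectivity:\\ A Linear Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Jackson and Thomassen conjectured that every $2k$-strong digraph has a spanning $k$-strong subdigraph without cycles of length two. We prove this up to a constant factor: every $(360k+128)$-strong digraph has such a subdigraph. The linear order is optimal.

The proof is a search by arc reversals. It alternates between the constraints on in-neighbourhoods and those on out-neighbourhoods, and postpones the damage done to one kind until it can be repaired inside a smaller set. Combined with the Sandwich Theorem of VC-theory, the result also places the number of $k$-strong orientations of a digraph between two counts of its highly connected subdigraphs.
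\end{abstract}

\section{Introduction}

Robbins~\cite{Rob} showed that every $2$-edge-connected graph has a strongly connected orientation, and Nash-Williams~\cite{NW} that every $2k$-edge-connected graph has a $k$-arc-connected one. Both theorems survive when some directions are prescribed. An \emph{orientation} of a digraph is obtained by deleting one arc from each cycle of length two. Every $2k$-arc-connected digraph has a $k$-arc-connected orientation (Frank~\cite{Fr}, Jackson~\cite{Ja}).

For vertex connectivity, Jackson and Thomassen~\cite{Th89} conjectured that every $2k$-strong digraph has a $k$-strong orientation. In the special case of undirected graphs, Thomassen~\cite{Th15} settled $k=2$. Garamv\"olgyi, Jord\'an, Kir\'aly and Vill\'anyi~\cite{GJKV} used rigidity theory to show that connectivity $320k^2$ suffices for graphs. Bai, Bang-Jensen and Yan~\cite{BBY} lowered the leading coefficient to $25/2$, and to $8$ for large $k$. These arguments need the freedom to direct every edge. For digraphs, bounds are known for semicomplete digraphs and related classes~\cite{Guo,ZBZY}, and under degree conditions~\cite{BW}. For general digraphs we know of no published bound depending on $k$ alone, for any $k\ge2$. See~\cite{BG} for background.

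In this paper we prove the following statements, for every $k\ge1$.
\begin{enumerate}[(i)]
\item Every $(360k+128)$-strong digraph has a $k$-strong orientation. In particular, so does every $(360k+128)$-connected graph.
\item Let $D$ be a digraph, and consider the subdigraphs obtained by deleting both arcs of some of its $2$-cycles. Then:
\begin{center}
\begin{tabular}{p{.27\linewidth}cp{.22\linewidth}cp{.22\linewidth}}
the number of these that are $(360k+128)$-strong & $\le$ & the number of $k$-strong orientations of $D$ & $\le$ & the number of these that are $k$-strong.
\end{tabular}
\end{center}
\end{enumerate}
The order of the bound in (i) cannot be improved: $K_{2k}$ is $(2k-1)$-connected, and each of its orientations has a vertex of out-degree less than $k$. We do not obtain the conjectured constant~$2$. Statement (ii) is an analogue, for vertex connectivity and for digraphs, of inequalities of Kozma and Moran~\cite{KM}.

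The difficulty in (i) is that reversing an arc to give a set a new in-neighbour may cost another set an out-neighbour. Reversing a whole path, the usual remedy for arc connectivity, can lose a unit at every separator vertex on the path. We reverse arcs one at a time, and tolerate violated out-constraints as long as the damage is confined to a set with few in-neighbours. Inside such a set there are many spare arcs, so the damage can be repaired by the same procedure with ``in'' and ``out'' exchanged.

Several ingredients are borrowed. The lexicographic search follows the alternating trees of Haxell~\cite{Hax}. Reversals guided by minimal tight sets appear, for arc connectivity, in the work of Frank~\cite{Fr} and Ito et al.~\cite{Ito}. Reducing strong connectivity to two rooted problems goes back at least to Khuller and Raghavachari~\cite{KR}. Lemma~\ref{lem:lp} is a variant of a rounding theorem of Fukunaga, Nutov and Ravi~\cite{FNR}, with the counting scheme of Bansal, Khandekar and Nagarajan~\cite{BKN}.

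\paragraph{Notational issue.} Here a digraph is \emph{$k$-strong} if it has more than $k$ vertices and stays strongly connected after deleting any fewer than $k$ vertices. In~\cite{KM} the same word refers to arc connectivity.

\section{Preliminaries}

\subsection{Neighbourhoods}

Digraphs are finite, without loops or parallel arcs. A cycle of length two is called an \emph{edge}, and an arc that belongs to no edge is \emph{fixed}. An arc is \emph{inside} a set if both its ends are in the set.

For a vertex set $X$, let $N^-(X)$ and $N^+(X)$ be its sets of in-neighbours and out-neighbours outside $X$. We write
\[
\rho(X)=|N^-(X)|,\qquad \delta(X)=|N^+(X)|,\qquad X^-=X\cup N^-(X),\qquad X^+=X\cup N^+(X).
\]

\begin{lemma}\label{lem:ineq}
For any vertex sets $X,Y$ in a digraph:
\begin{enumerate}[(i)]
\item $\rho(X\cap Y)+\rho(X\cup Y)\le\rho(X)+\rho(Y)$, and likewise for $\delta$.
\item $\rho(X\setminus Y^+)+\delta(Y\setminus X^-)\le\rho(X)+\delta(Y)$.
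\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $\rho(X)=|X^-|-|X|$, and $|X^-|$ is a coverage function.

(ii) No vertex of $Y$ has an arc into $X\setminus Y^+$. Hence
$N^-(X\setminus Y^+)\subseteq (N^-(X)\setminus Y)\cup(X\cap N^+(Y))$. Symmetrically,
$N^+(Y\setminus X^-)\subseteq (N^+(Y)\setminus X)\cup(Y\cap N^-(X))$. Add the sizes.
\end{proof}

\subsection{Shattering}

A system $\s\subseteq\{0,1\}^E$ \emph{shatters} $X\subseteq E$ if every assignment on $X$ extends to a member of $\s$. It \emph{strongly shatters} $X$ if a single assignment on $E\setminus X$ extends all of them. Let $\str(\s)$ and $\sstr(\s)$ be the two families of such sets $X$.

\begin{theorem}[Sandwich Theorem~\cite{Pa,BR}; see~\cite{KM}]\label{thm:sandwich}
For every system, $|\sstr(\s)|\le|\s|\le|\str(\s)|$.
\end{theorem}

\section{Reserving fixed arcs}

Our main result is the following.

\begin{theorem}\label{thm:main}
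Every $(360k+128)$-strong digraph has a $k$-strong orientation.
\end{theorem}

We obtain it from two statements. The first is proved in this section and the second in \S\,\ref{sec:reorient}.

\begin{proposition}\label{prop:prep}
From every $(36K+20)$-strong digraph one can delete at most one arc of each edge so that the result is $K$-strong, and every vertex has at least $K$ entering and at least $K$ leaving fixed arcs.
\end{proposition}

\begin{theorem}\label{thm:core}
Let $K=10k+3$. If $D$ is $K$-strong and every vertex has at least $K$ entering and at least $K$ leaving fixed arcs, then $D$ has a $k$-strong orientation.
\end{theorem}

Since $36(10k+3)+20=360k+128$, these imply Theorem~\ref{thm:main}.

Let $q=2K$ and $K_0=18q+20$. Let $D$ be $K_0$-strong on the vertex set $V$, let $d(v)$ be the number of edges at $v$, and fix $Q\subseteq V$ with $|Q|=q$. A \emph{biset} is a pair $(X,S)$ of disjoint subsets of $V$ with $X\ne\emptyset$. Its \emph{inner set} is $X$ and its \emph{outer set} is $X\cup S$. An arc \emph{covers} it if its head is in $X$ and its tail is outside $X\cup S$. For a set $J$ of arcs, put
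\[
f_J(X,S)=q-|S|-|X\cap Q|-|\{e\in J: e\text{ covers }(X,S)\}|.
\]
This function is supermodular on bisets with intersecting inner sets, where union and intersection act on the inner and outer sets separately.

\begin{lemma}\label{lem:lp}
There is a set $J$ of arcs of $D$ with $f_J\le0$ such that, for each vertex $v$, at most $q$ arcs of $J$ enter $v$, and at most $2qd(v)/K_0+2q+5$ non-fixed arcs of $J$ leave $v$.
\end{lemma}
\begin{proof}
Initially $J$ consists of the fixed arcs, the set $F$ of undecided arcs consists of all other arcs, and $b(v)=qd(v)/K_0$. Let $T$ be the set of tails of arcs of $F$. Consider the vectors $x\in[0,1]^F$ that give weight at least $f_J(X,S)$ to the arcs covering each biset, and weight at most $b(v)$ to the arcs leaving each $v\in T$.

The constant vector $q/K_0$ is feasible. Indeed, if $X\cup S=V$ then $f_J(X,S)\le0$. Otherwise, by Menger's theorem, $|S|$ plus the number of covering arcs of $D$ is at least $K_0$.

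While $F\neq\emptyset$, take an extreme point $x$ and perform one of the following steps.
\begin{itemize}
\item Discard an arc with $x_e=0$.
\item Move an arc with $x_e\ge1/2$ to $J$, and subtract $x_e$ from the bound $b$ of its tail.
\item If at most $2q+5$ arcs of $F$ leave some $v\in T$, move all of them to $J$.
\end{itemize}
Each step preserves feasibility. Once $F$ is empty, $f_J\le0$ and the bound on leaving arcs holds.

Suppose that $0<x_e<1/2$ for all $e\in F$. We show that the third step applies. Standard uncrossing (see~\cite{FNR}) gives a family $\mathcal L$ of bisets with the following properties. Their constraints are tight and linearly independent, $f_J>0$ on $\mathcal L$, and $|F|\le|\mathcal L|+|T|$. Any two members have disjoint inner sets or are nested in both the inner and the outer set. Thus $\mathcal L$ is a forest.

For $L\in\mathcal L$, let $F^+(L)$ be the arcs of $F$ covering $L$ but no child of $L$, and $F^-(L)$ those covering a child but not $L$. Each arc lies in at most one set of each kind. The number
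\[
a(L)=|F^+(L)|-x(F^+(L))+x(F^-(L))
\]
is an integer by tightness, and is positive by independence. Also $\sum_L a(L)\le|F|$, so $\sum_L(a(L)-1)\le|T|$. If $F^-(L)=\emptyset$, then $a(L)>x(F^+(L))\ge1$. Hence at most $|T|$ members have $F^-(L)=\emptyset$, and these include the leaves.

The forest therefore splits into at most $2|T|$ vertical paths, in each of which every member except the lowest has exactly one child. For such a member $L$ with $F^-(L)\neq\emptyset$, choose $v\in T$ in the outer set of $L$ but not in that of its child. Along one path these vertices are distinct, and fewer than $q$ of them lie outside the inner set of the top member. For each of the others, the smallest member whose inner set contains it lies on this path. Altogether
\[
|\mathcal L|\le 2|T|+|T|+2q|T|+|T|.
\]
So $|F|\le(2q+5)|T|$, and the third step applies.

Finally, delete arcs from $J$ as long as $f_J\le0$. Every remaining arc entering $v$ covers a biset with $f_J=0$. The intersection of these bisets also has $f_J=0$ and is covered by all these arcs. So there are at most $q$ of them.
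\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:prep}]
Let $H$ be the union of the set given by Lemma~\ref{lem:lp} and the set given by the same lemma with all directions reversed. Suppose $V=A\cup S\cup B$ is a partition with $A,B\neq\emptyset$ and no arc of $H$ from $A$ to $B$. Then $|S|+|B\cap Q|\ge q$ and $|S|+|A\cap Q|\ge q$, so $|S|\ge K$. Hence $H$ is $K$-strong.

A vertex with $d(v)<K_0/2$ already has enough fixed arcs. At any other vertex, the number of edges with no arc in $H$ is at least
\[
d(v)-4qd(v)/K_0-6q-10\ \ge\ K_0/2-8q-10\ =\ 2K.
\]
Orient the edges with no arc in $H$ so that their in-degree and out-degree differ by at most one at each vertex.
\end{proof}

\section{Reorienting the edges}\label{sec:reorient}

In this section we prove Theorem~\ref{thm:core}. Let $D$ be as in that theorem, with vertex set $V$. Put $\ell=2k$, so that $K=5\ell+3$. The words ``edge'' and ``fixed'' now always refer to $D$. Every definition and statement below has a \emph{mirror} version, obtained by reversing all arcs.

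\subsection{States and tight sets}

Choose $\ell+1$ vertices of $V$ as \emph{roots}, and join each root in both directions to a new vertex of its own. A \emph{token} is a single arc between a vertex of $V$ and another new vertex, which has no other arcs. It is \emph{entering} if its head is in $V$, and \emph{leaving} otherwise.

\begin{definition}
A \emph{state} is a digraph $M$ consisting of the fixed arcs, the arcs added at the roots, at most one arc of each edge, and any number of tokens. An edge with no arc in $M$ is \emph{missing}. A missing edge may be declared \emph{tied} at one of its ends, by assigning to it a token at that end. Different edges get different tokens. A vertex is \emph{marked} if it is an end of a missing edge that is not tied at that vertex.
\end{definition}

Missing edges occur only temporarily. Ties and marks are used to count them.

A digraph \emph{feeds} $\Omega\subseteq V$ if $\rho(X)\ge\ell$ for every nonempty $X\subseteq\Omega$. It \emph{drains} $R\subseteq V$ if $\delta(Y)\ge\ell$ for every nonempty $Y\subseteq R$. We aim for a state without tokens or missing edges that feeds and drains $V$.

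Let $M$ feed $\Omega$. A set $X\subseteq\Omega$ is \emph{tight} if $\rho(X)=\ell$. It is a \emph{blocker} of an arc $g$ if it is nonempty and $\rho_{M-g}(X)<\ell$. Equivalently, $X$ is tight, $g$ enters $X$, and the tail of $g$ has no other arc into $X$. An arc with no blocker is \emph{free}. An \emph{exit} of $X$ is an arc of $M$ that belongs to an edge and goes from $X$ to $V\setminus X^-$. Reversing an exit gives $X$ a new in-neighbour.

\begin{lemma}\label{lem:tight}
Let the state $M$ feed $\Omega$, and let $B$ be tight.
\begin{enumerate}[(i)]
\item Both $B$ and $V\setminus B$ have at least $4\ell+3$ vertices.
\item The union and intersection of two intersecting tight sets are tight.
\item Let $X$ be a blocker of $g=(w,z)$. If $z\in B$, then $X\cap B$ is a blocker of $g$. If $w\in B$ and $z\notin B$, then $X\cap B=\emptyset$.
\item If $M'$ differs from $M$ only in arcs inside $B$, and feeds $B$, then it feeds $\Omega$.
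\end{enumerate}
\end{lemma}
\begin{proof}
(i) A vertex of $B$ has $K$ in-neighbours by fixed arcs, at most $\ell$ of them outside $B$. If $B^-\supseteq V$, then each root would account for its own member of $N^-(B)$, contradicting $\rho(B)=\ell$. So some vertex of $V$ lies outside $B^-$, and its $K$ out-neighbours by fixed arcs are outside $B$.

(ii) This follows from Lemma~\ref{lem:ineq}(i).

(iii) Apply Lemma~\ref{lem:ineq}(i) in $M-g$, where $\rho(X)=\ell-1$. Suppose $z\in B$. If $X\cup B$ is a blocker then so is $B$. Hence in all cases $\rho(B)\le\rho(X\cup B)$, and $\rho(X\cap B)\le\ell-1$. Now suppose $w\in B$, $z\notin B$ and $X\cap B\ne\emptyset$. Then $g$ enters neither $X\cap B$ nor $X\cup B$, so $2\ell\le2\ell-1$, a contradiction.

(iv) A set disjoint from $B$ keeps its in-neighbours, and so does a superset of $B$. For any other $X\subseteq\Omega$, use $\rho(X)\ge\rho(X\cap B)+\rho(X\cup B)-\ell$.
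\end{proof}

By (iii), an arc that is not free has a \emph{least blocker}, which lies in every tight set containing its head. We repeatedly use the following observation.
\begin{quote}
$(*)$ Let $Z$ be the least blocker of $g$. Deleting a free arc with head outside $Z$ does not change this. If adding an arc then stops $Z$ from being a blocker, every remaining blocker of $g$ properly contains $Z$.
\end{quote}
Indeed, the deletion does not affect subsets of $Z$, and the addition creates no blockers.

\subsection{Enclosures}

Let $\D$ be a family of disjoint tight sets, called \emph{blocks}. We obtain $M[\D]$ from $M$ by adding all possible arcs inside each block. For a tight set $X$, let $X^*$ be the union of $X$ and the blocks that it meets. This set is tight, and has the same in-neighbours in $M$ and in $M[\D]$.

Fix $\Lambda\subseteq V$. It will be the set inside which edges may be changed.

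\begin{definition}
A set $Y\subseteq V$ is an \emph{enclosure} for $(M,\D)$ if $|Y\setminus\Lambda|\le\ell$ and $\delta_{M[\D]}(Y)\le\ell$. As a special case, $V$ is an enclosure if $\Lambda=V$ and no edge is tied. For an enclosure, $Y^+$ is always computed in $M[\D]$.
\end{definition}

A block that meets $Y$ lies in $Y^+$. The set $Y^+$ does not grow when we do any of the following:
\begin{itemize}
\item change arcs inside $Y$ or inside a block;
\item add an entering token;
\item replace a block by subsets of it;
\item merge blocks into a set contained in $Y^+$.
\end{itemize}
Thus these operations preserve $Y$, and every enclosure containing $Y$, as an enclosure.

\begin{lemma}\label{lem:supply}
Let $M$ feed $\Omega$ and let $Y$ be an enclosure for $(M,\D)$.
\begin{enumerate}[(i)]
\item If $X\subseteq Y^+$ is tight and $X\cap\Lambda$ has at most two marked vertices, then $X$ has $\ell+1$ vertex-disjoint exits inside $Y\cap\Lambda$.
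\item Suppose $\Omega\cap\Lambda$ has at most two marked vertices. Let $\T$ be a family of disjoint tight sets, each contained in a block, whose union $U$ meets $Y$. Then some member of $\T$ has an exit inside $Y\cap\Lambda$ with head outside $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Lemma~\ref{lem:tight}(i), K\"onig's theorem and the connectivity of $D$, there are $4\ell+3$ vertex-disjoint arcs $(z,x)$ of $D$ with $z\in V\setminus X$ and $x\in X$. Let $\Gamma=Y^+\setminus(Y\cap\Lambda)$, or $\Gamma=\emptyset$ in the special case. Then $|\Gamma|\le2\ell$. Discard the following arcs.
\begin{itemize}
\item Those with $z\in N^-(X)$, and those whose edge is tied at $x$ by an entering token. They account for distinct members of $N^-(X)$, so there are at most $\ell$.
\item Those with an end in $\Gamma$, and those with $x\in Y$ whose edge is tied at $x$ by a leaving token. They account for distinct members of $\Gamma$, so there are at most $2\ell$.
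\item The at most two with $x\in\Lambda$ marked.
\end{itemize}
At least $\ell+1$ arcs remain. For each of them, $x\in Y\cap\Lambda$. The arc $(z,x)$ is not in $M$, so it belongs to an edge, and this edge is not missing. Thus $(x,z)$ is an exit of $X$. Finally, $z\in Y^+\cap V$ and $z\notin\Gamma$, so $z\in Y\cap\Lambda$.

(ii) Let $r\ge1$ members meet $Y$. They lie in $Y^+$, so (i) gives $r(\ell+1)$ exits with distinct tails and with heads in $Y$. Each of the $r$ members is entered by at most $\ell$ of these exits.
\end{proof}

\begin{lemma}\label{lem:shrink}
Let $M$ feed $\Omega$ and let $Y$ be an enclosure. Let $g$ be an arc inside $Y$ with its tail in a block $B$ and its head outside $B$. If $g$ has a blocker $X$ with $X^*\not\subseteq Y^+$, then there is an enclosure $Y'\subsetneq Y$ meeting every tight subset of $B$.
\end{lemma}
\begin{proof}
Work in $M[\D]$ and put $Y'=Y\setminus(X^*)^-$. This set omits the head of $g$. We have $Y\ne V$ and $\rho(X^*\setminus Y^+)\ge\ell=\rho(X^*)$. So Lemma~\ref{lem:ineq}(ii) gives $\delta(Y')\le\delta(Y)\le\ell$. By Lemma~\ref{lem:tight}(iii), $X^*$ is disjoint from $B$. Hence $Y'$ contains all but at most $2\ell$ vertices of $B$, and Lemma~\ref{lem:tight}(i) applies.
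\end{proof}

\subsection{One direction}

We first treat the simpler problem in which out-neighbourhoods are ignored. It shows the search in its basic form, and is needed later.

\begin{lemma}\label{lem:one}
Let $M$ feed $\Omega$, with at most two marked vertices in $\Omega\cap\Lambda$. Let $\T$ be a family of disjoint tight sets with union $U$, and let $Y$ be an enclosure for $(M,\T)$ that meets $U$. By reversing arcs of edges inside $(Y\cap\Lambda)\setminus U$, we can reach a state that feeds $\Omega$ and in which some member of $\T$ has a free exit inside $Y\cap\Lambda$ with head outside $U$.
\end{lemma}
\begin{proof}
We use induction on $|Y|$, and for fixed $|Y|$ on $|\Omega\setminus U|$. Let $g$ be an exit given by Lemma~\ref{lem:supply}(ii). Consider the states that feed $\Omega$ and are reachable by the permitted reversals. In all of them the members of $\T$ are tight, $Y$ is an enclosure, and $g$ is an exit. If $g$ is free in one of them, we are done. Otherwise choose one in which the least blocker $Z$ of $g$ is as large as possible.

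If $Z^*\not\subseteq Y^+$, apply induction to the enclosure given by Lemma~\ref{lem:shrink}. If $Z^*\subseteq Y^+$, replace the members meeting $Z$ by $Z^*$. The set $Y$ remains an enclosure, and the union of the family has grown. Induction gives a state with the same arcs into $U\cup Z$, and with a free exit $a$ of a member of the new family, whose head is outside $U\cup Z$.

If the tail of $a$ is in $U$, then $a$ is an exit of a member of $\T$, as required. Otherwise $a$ is an exit of $Z$, and reversing it is permitted. By $(*)$, this contradicts the choice of the state.
\end{proof}

\subsection{Both directions}

\begin{definition}
A \emph{frame} for a state is a triple $(R,\Lambda,\Omega)$ of subsets of $V$ with $\Lambda\subseteq R$, such that either
\[
|R\setminus\Lambda|\le\ell,\qquad \delta(R)\le\ell,\qquad \Omega\subseteq\Lambda\cup N^+(R),
\]
or else $R=\Lambda=V$ and no edge is missing. In the second case the frame is \emph{outer}.
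\end{definition}

In every frame, $R\cap\Omega\subseteq\Lambda$ and $|\Omega\setminus\Lambda|\le\ell$. Also $\Omega\subseteq R^+$, so $R$ is an enclosure for any family of blocks.

Along with a frame we allow a set of \emph{special} arcs of edges, all with heads outside $\Omega$. For an outer frame this set is empty. To \emph{turn} an ordinary arc of an edge is to reverse it. To turn a special arc is to delete it and tie its edge at the tail, by a new entering token. This marks no new vertex of $\Omega$.

\begin{proposition}\label{prop:repair}
Let $(R,\Lambda,\Omega)$ be a frame for a state that drains $R$, with at most one marked vertex in $\Omega\cap\Lambda$. By turning some arcs inside $\Lambda$ with tails in $\Omega$, we can reach a state that feeds $\Omega$ and drains $R$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
Orient the edges arbitrarily and add $\ell$ leaving tokens at each vertex. This state drains $V$. Proposition~\ref{prop:repair}, for the frame $(V,V,V)$, makes it feed $V$. Remove the tokens and apply the mirror proposition. We obtain a state without tokens or missing edges that feeds and drains $V$.

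Suppose $V=A\cup S\cup B$ is a partition with $A,B\ne\emptyset$ and no arc from $A$ to $B$. Then
\[
2\ell\le\delta(A)+\rho(B)\le2|S|+\ell+1,
\]
because each root contributes at most one new vertex to these two neighbourhoods. As $\ell=2k$, we get $|S|\ge k$.
\end{proof}

We prove Proposition~\ref{prop:repair} and its mirror together, by induction on $|\Lambda|$. Assuming both for smaller $|\Lambda|$, we establish:

\begin{lemma}\label{lem:token}
Let $(R,\Lambda,\Omega)$ be a frame for a state $M_0$ that feeds $\Omega$ and drains $R$. Let $g_1$ be a token entering $t\in\Omega$ that ties no edge. Suppose that no vertex of $\Omega\cap\Lambda$ other than $t$ is marked. By turning some arcs inside $\Lambda$ with tails in $\Omega$, we can reach a state $M$ such that $M-g_1$ feeds $\Omega$ and drains $R$.
\end{lemma}

The lemma implies the proposition. If $\Omega\cap\Lambda$ has no marked vertex, add $\ell$ entering tokens at each vertex of $\Omega$, and remove them one at a time. If $t$ is its marked vertex, first do this for $\Omega\setminus\{t\}$. Then add $\ell$ entering tokens at $t$, and remove them one at a time. The remainder of this section proves Lemma~\ref{lem:token}.

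\subsection{Lists and cleaning}

A state is \emph{complete} if it arises from $M_0$ by turning arcs as allowed in Lemma~\ref{lem:token}. It is \emph{open at $g$} if it arises from a complete state by deleting an arc $g$ of an edge. A pair $(M,\D)$ is \emph{admissible} if $M$ feeds $\Omega$, the family $\D$ consists of disjoint tight sets, and $M[\D]$ drains $R$. So $M$ itself may violate out-constraints, but only in ways hidden by the blocks.

\begin{definition}
A \emph{list} for an admissible pair is a sequence of entries. Entry $i$ is either an enclosure or an \emph{item} $(g_i,Z_i)$, where $Z_i$ is the least blocker of the arc $g_i$ and is contained in a block. Let $U_i$ be the union of the sets $Z_j$ with $j\le i$. Let $Y_i$ be the last enclosure among the entries before $i$, or $R$ if there is none. We require:
\begin{enumerate}[(a)]
\item Entry $1$ is an item, whose arc is the token $g_1$.
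\item An enclosure in position $i$ is a proper subset of $Y_i$ and meets $U_{i-1}$.
\item The arc of an item in position $i>1$ is a \emph{candidate at $i$}. This means that it is inside $Y_i\cap\Lambda$, its head is outside $U_{i-1}$, and it is an exit of $Z_p$, where $p<i$ is the least index such that $Z_p$ contains its tail. We call $p$ its \emph{parent}.
\end{enumerate}
\end{definition}

By Lemma~\ref{lem:tight}(ii), merging intersecting sets $Z_j$ with $j\le i$ partitions $U_i$ into tight sets. We call them the \emph{components} of $U_i$. Each lies in a block.

A block $B$ \emph{improves} item $j$ if $Z_j\subseteq B$ and some arcs of edges inside $B\cap\Lambda$ can be reversed so that:
\begin{itemize}
\item the new state feeds $\Omega$ and retains every arc with head in $U_j$;
\item the entries before $j$ still form a list;
\item every blocker of $g_j$, if there is any, properly contains $Z_j$.
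\end{itemize}
Such a change preserves admissibility. By Lemma~\ref{lem:tight}(iii) and (iv), it remains available after changes to arcs with heads outside $B$, as long as the pair stays admissible and the list stays valid.

\begin{lemma}[Cleaning]\label{lem:clean}
Let $(M,\D)$ be admissible and $B\in\D$. Assume one of the following.
\begin{enumerate}[(a)]
\item $M$ is open at an arc with exactly one end in $B$, and has a list of length $i\ge1$.
\item $M$ is a complete state minus $g_1$, and $i=0$, $U_0=\emptyset$.
\end{enumerate}
Suppose that $B$ improves no item $j\le i$. Then we can reverse arcs inside $B\cap\Lambda$, and replace $B$ by the components of $U_i$ inside it, so that the pair stays admissible and the list stays valid.
\end{lemma}

We call this operation \emph{cleaning $B$ to level $i$}.

\begin{proof}
Let $U=U_i\cap B$ and let $\T$ be the family of components inside $B$. Put
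\[
\Lambda'=B\cap\Lambda,\qquad \Omega'=(R\cap B^-)\setminus U.
\]
Then $(B,\Lambda',\Omega')$ is a mirror frame. Indeed, $|B\setminus\Lambda'|\le\ell$ and $\rho(B)=\ell$, and $R\cap\Omega\subseteq\Lambda$ gives $\Omega'\subseteq\Lambda'\cup N^-(B)$.

The only possible marked vertices of $\Lambda'$ are $t$ and, in case (a), one end of the open arc. In case (a), $t\in Z_1$, so $t\in B$ implies $t\in U$. Thus $\Omega'\cap\Lambda'$ has at most one marked vertex. By Lemma~\ref{lem:supply}(i), $B$ has an exit inside $\Lambda$, so $|\Lambda'|<|\Lambda|$.

For this mirror frame, declare special each arc of an edge from $U$ to $\Omega'$ whose reversal would stop some $Z_j$, $j\le i$, from being a blocker of $g_j$. The mirror of Proposition~\ref{prop:repair} gives a state $M_1$ that feeds $B$ and drains $\Omega'$. Only arcs inside $\Lambda'$ with heads in $\Omega'$ have been turned. In particular, all arcs with heads in $U$ are retained. Reversals of ordinary arcs add no in-neighbour to any $Z_j$ in $M-g_j$, so they preserve the list.

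\emph{No special arc has been turned.} Otherwise, put the turned special arcs back and remove their leaving tokens. By Lemma~\ref{lem:tight}(iv), the resulting state feeds $\Omega$, and each restored arc is free in it. Reverse one of them, and let $j$ be least such that $Z_j$ stops being a blocker of $g_j$. By $(*)$, $B$ improves item $j$, a contradiction.

So $M_1$ differs from $M$ only by reversals inside $\Lambda'$. It feeds $\Omega$, and the list is valid. Let $\D_1=(\D\setminus\{B\})\cup\T$. It remains to show that $\delta(Y)\ge\ell$ in $M_1[\D_1]$ for every nonempty $Y\subseteq R$. We compute in that digraph.

\emph{Case 1: $Y\cap B=\emptyset$, or $B\subseteq Y^+$.} If $Y\cap B=\emptyset$, then $Y$ has the same out-neighbours as in $M[\D]$. The same is true if $Y$ meets $B$ and $B\subseteq Y^+$.

\emph{Case 2: $B\not\subseteq Y^+$ and $Y\not\subseteq B^-$.} By Lemma~\ref{lem:ineq}(ii) and Case 1,
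\[
\delta(Y)\ge\rho(B\setminus Y^+)+\delta(Y\setminus B^-)-\rho(B)\ge\ell.
\]

\emph{Case 3: $Y\subseteq B^-$.} If $Y$ avoids $U$, then $Y\subseteq\Omega'$ and we are done. Suppose that $Y$ meets $U$ and $\delta(Y)<\ell$. Since $Y\setminus\Lambda'\subseteq N^-(B)$, the set $Y$ is an enclosure for $(M_1,\T)$ with respect to $\Lambda'$. Apply Lemma~\ref{lem:one}, with $B$ and $\Lambda'$ in place of $\Omega$ and $\Lambda$. Without changing any arc into $U$, we obtain a free exit of a member of $\T$, inside $\Lambda'$ and with head outside $U$. Reversing it shows, as above, that $B$ improves an item. This is a contradiction.
\end{proof}

\subsection{Removing a token}

Suppose that Lemma~\ref{lem:token} fails. Then
\begin{quote}
$(\dagger)$ no pair $(M-g_1,\D)$ with $M$ complete is admissible.
\end{quote}
Otherwise, cleaning the blocks one by one to level $0$ would give the required state.

In particular, $g_1$ has a least blocker $Z_1$ in $M_0$, and $(g_1,Z_1)$ is a list for $(M_0,\{Z_1\})$. Give an item the rank $|Z_i|$, and an enclosure the rank $|V|+1$. Lists have bounded length, since each item enlarges $U_i$ and each enclosure is smaller than the previous one. Among all lists for admissible pairs with a complete state, fix one whose sequence of ranks is lexicographically largest. A proper extension of a sequence counts as larger. Let $m$ be its length. From now on, entries refer to this list.

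Let an admissible pair with a complete state have the first $i-1$ entries as a list, and let $g$ be a candidate at $i$. Call $g$ \emph{obstructed} if one of the following holds:
\begin{itemize}
\item $(M-g)[\D]$ does not drain $R$;
\item the ends of $g$ are not in a common block, and some blocker $X$ of $g$ has $X^*\not\subseteq Y_i^+$.
\end{itemize}

\emph{If entry $i$ is an item, or $i=m+1$, then $g$ is not obstructed.} To see this, it suffices to find an enclosure that can be placed in position $i$, since that gives a larger list. For the second kind of obstruction, Lemma~\ref{lem:shrink} provides one. For the first kind, some $Y'\subseteq R$ contains the tail of $g$, omits its head, and has $\delta(Y')=\ell$ in $M[\D]$. Then $Y_i\cap Y'$ will do. This is clear if $Y_i=V$. Otherwise it follows from Lemma~\ref{lem:ineq}(i), as $\delta(Y_i\cup Y')\ge\ell$.

The token $g_1$ has no obstruction of either kind, because it leaves no subset of $R$ and $\Omega\subseteq R^+$.

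\begin{lemma}\label{lem:claims}
For $1\le i\le m+1$, neither of the following can occur for an admissible pair $(M,\D)$ that has the first $i-1$ entries as a list.
\begin{enumerate}
\item[$(A_i)$] $M$ is complete, $g$ is a candidate at $i$ (or $g=g_1$ if $i=1$), and either $i=m+1$, or entry $i$ is an item and all blockers of $g$ have more than $|Z_i|$ vertices.
\item[$(B_i)$] $i>1$, and $M$ is open at an arc $g$ that, when restored, is a candidate at $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $i$.

\emph{Excluding $(A_i)$, given that $(B_i)$ is excluded.} The arc $g$ is not obstructed. If it is free, then $(M-g,\D)$ is admissible, and we have $(B_i)$ or a contradiction to $(\dagger)$.

Otherwise let $Z$ be its least blocker. Then $Z^*\subseteq Y_i^+$. When both ends of $g$ lie in one block, this holds because $Z$ lies in that block. Replace the blocks meeting $Z$ by $Z^*$, and put $(g,Z)$ in position $i$. This gives a larger list.

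\emph{Excluding $(B_i)$.} Let $g=(w,z)$ have parent $p$. Discard the entries after $p$. Let $h$ be the arc produced by turning $g$, so that $h$ is $(z,w)$ or a token entering $w$. Both $M+g$ and $M+h$ are complete, and adding $g$ or $h$ preserves the enclosures in the list. Note that $z\notin U_p$ and $w\in Z_p\setminus U_{p-1}$. By $(*)$, in $M+h$ all blockers of $g_p$ properly contain $Z_p$.

Let $B_w$ be the block containing $w$. If it is tight in $M+h$, then $(M+h,\D)$ is admissible and gives $(A_p)$. So assume that it is not. Then $z\notin B_w$. Let $B_z$ be the block containing $z$, if there is one. If there is none, instructions to clean it are void.

Let $j_w$ and $j_z$ be the least indices, at most $p$, of items improved by $B_w$ and $B_z$ respectively. Use $\infty$ if there is no such item. Finite values of $j_w$ and $j_z$ are distinct, since the blocks are disjoint.

\emph{Case 1: $j_w<j_z$.} Clean $B_z$ to level $j_w$. Now $z$ is in no block. Carry out the improvement in $B_w$ and restore $g$. The pair is admissible and gives $(A_{j_w})$.

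\emph{Case 2: $j_z<j_w$.} Here $j_z<p$, since $Z_p\subseteq B_w$. Clean $B_w$ to level $j_z$. Now $w$ is in no block. Carry out the improvement in $B_z$ and add $h$. The pair is admissible and gives $(A_{j_z})$.

\emph{Case 3: $j_w=j_z=\infty$.} Clean both blocks to level $p$, and call the resulting pair $(M,\D)$ again. Now $z$ is in no block, and the block $B$ containing $w$ is the component of $U_p$ that contains $Z_p$. The pair $(M+g,\D)$ is admissible and has the first $p$ entries as a list. Hence $g_p$ is not obstructed in it.

The tail of $g_p$ is outside $B$. This is clear for $p=1$. For $p>1$, Lemma~\ref{lem:tight}(iii) shows that the component of $U_{p-1}$ containing this tail is disjoint from $Z_p$. We distinguish two possibilities in $M+h$.

\emph{(a) The arc $g_p$ has a least blocker $Z'$ in $M+h$.} Then $Z'\supsetneq Z_p$. The set $Z'$ is also a blocker in $M$, and in $M+g$, since $w\in Z'$. Form $Z'^*$ in $(M,\D)$. As $g_p$ is not obstructed, $Z'^*\subseteq Y_p^+$. Adding $h$ gives $Z'$ no new in-neighbour, so $Z'^*$ stays tight in $M+h$. It contains $B$, the only block affected by $h$. Merging the blocks that meet $Z'$ into $Z'^*$ therefore gives an admissible pair with state $M+h$. Putting $(g_p,Z')$ in position $p$ gives a larger list, a contradiction.

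\emph{(b) The arc $g_p$ is free in $M+h$.} We claim that $(M+h-g_p,\D)$ is admissible. The state feeds $\Omega$. The set $Z_p$ has lost one in-neighbour and gained one, and the components of $U_{p-1}$ are unaffected. So $B$ is tight by Lemma~\ref{lem:tight}(ii). The other blocks are unaffected.

Suppose that a nonempty $Y\subseteq R$ has $\delta(Y)<\ell$ in $(M-g_p)[\D]$. Since $M[\D]$ drains $R$, the head of $g_p$ is then outside $Y^+$. That head lies in the block $B$, so $Y$ is disjoint from $B$, and $w\notin Y$. Hence $\delta(Y)<\ell$ also in $(M+g-g_p)[\D]$. This says that $g_p$ is obstructed, which is false. The claim follows.

The first $p-1$ entries still form a list. So we have $(B_p)$ if $p>1$, and a contradiction to $(\dagger)$ if $p=1$.
\end{proof}

Finally, consider the admissible pair to which our largest list belongs. The enclosure $Y_{m+1}$ meets $U_m$. This follows from requirement (b) if the list contains an enclosure, and otherwise from $Z_1\subseteq R^+$ and $|Z_1|>\ell$. Lemma~\ref{lem:supply}(ii), applied to the components of $U_m$, gives a candidate at $m+1$. This is $(A_{m+1})$, contradicting Lemma~\ref{lem:claims}. Lemma~\ref{lem:token} follows, and with it Proposition~\ref{prop:repair}, Theorem~\ref{thm:core} and Theorem~\ref{thm:main}. \qed

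\section{Systems of $k$-strong orientations}

Let $D$ be any digraph and $E$ its set of edges. Labelling the two arcs of each edge by $0$ and $1$ identifies the orientations of $D$ with $\{0,1\}^E$. Let $\s_k$ be the system of $k$-strong orientations. For $X\subseteq E$, let $D-X$ be obtained by deleting both arcs of every edge in $X$.

\begin{theorem}\label{thm:count}
For every digraph $D$,
\[
|\{X\subseteq E: D-X\text{ is }(360k+128)\text{-strong}\}|\ \le\ |\s_k|\ \le\ |\{X\subseteq E: D-X\text{ is }k\text{-strong}\}|.
\]
\end{theorem}
\begin{proof}
We follow the argument used in~\cite{KM} for arc connectivity. If $D-X$ is $(360k+128)$-strong, Theorem~\ref{thm:main} gives a $k$-strong orientation of it. This stays $k$-strong however $X$ is oriented, so $X\in\sstr(\s_k)$.

Now let $X\in\str(\s_k)$, and let $V=A\cup S\cup B$ be a partition with $A,B\ne\emptyset$ and $|S|<k$. Orient $X$ with no arc from $A$ to $B$. A $k$-strong extension has an arc from $A$ to $B$, and this arc lies in $D-X$. So $D-X$ is $k$-strong. Theorem~\ref{thm:sandwich} gives both inequalities.
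\end{proof}

\section{Conclusion and further work}

The connectivity that forces a $k$-strong orientation of a digraph lies between $2k$ and $360k+128$. The exact conjecture of Jackson and Thomassen remains open. Most of our constant is spent in Proposition~\ref{prop:prep}, whose purpose is to make all tight sets large. Approaching $2k$ would seem to require a direct treatment of small tight sets.

The search in \S\,\ref{sec:reorient} terminates by a lexicographic argument, which gives no polynomial bound on its length. It would be interesting to find the orientation in polynomial time. Another question is whether Theorem~\ref{thm:main} has a local version for graphs, in which each pair of vertices keeps a constant fraction of its internally disjoint paths, as in the strong form of the theorem of Nash-Williams.

\end{document}
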